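\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym,amsfonts}

\title[Pluricanonical embeddings]{Pluricanonical embeddings of
Gorenstein canonical models in nearly linear degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\rounddown}[1]{\lfloor{#1}\rfloor}
\newcommand{\roundup}[1]{\lceil{#1}\rceil}

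\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\begin{abstract}
Let $X$ be a projective $n$-fold with canonical singularities whose
canonical divisor is ample and Cartier. We show that the $r$-canonical
map is an embedding for $r\ge Cn\log(n\mu)$, where $\mu$ is the largest
multiplicity of a point of $X$ and $C$ is an absolute constant. For
local complete intersections, $r\ge Cn\log n$ suffices.
\end{abstract}
\maketitle

\section{\bf Introduction}

A variety of general type is studied through its canonical model, and
a basic problem is to find which multiple of the canonical divisor
embeds that model. Write $\Phi_r$ for the map given by $|rK_X|$.
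Bombieri \cite{Bom} proved that $\Phi_r$ embeds the canonical model of
a surface, singular points included, for all $r\ge 5$. This paper
treats the same problem in arbitrary dimension, for canonical models on
which $K_X$ is Cartier.

Birationality and base point freeness are by now known in degrees
linear in the dimension $n$. J. A. Chen, M. Chen and D.-Q. Zhang
\cite{CCZ} proved that $\Phi_5$ is birational for Gorenstein minimal
3-folds of general type. Han \cite{Han} obtained birationality in
degree $(1.776\ldots+o(1))n$ whenever $K_X$ is Cartier, nef and big. He
also proved a linear bound towards Fujita's freeness conjecture on
smooth varieties, and a proof of that conjecture is given in
\cite{OAI}.

Tangent vectors are harder to separate. The bounds of Demailly
\cite{De} and Siu \cite{Siu} for the very ampleness of $2K_X+mL$ are
exponential in $n$. For pluricanonical systems one does better by
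starting from a free multiple of $K_X$ and applying Castelnuovo-Mumford
regularity, at the cost of a further factor $n$ (see \cite{Ko1},
\cite{AS}, \cite{Hei}). With \cite{Han} or \cite{OAI}, this embeds a
smooth $X$ in degree $O(n^2)$. With Koll\'ar's version \cite{Ko3} of
the theorem of Angehrn and Siu, it embeds a singular $X$ in degree
$O(n^3)$.

We show that a nearly linear degree is enough, and that the
singularities enter only through a logarithm.

\begin{thm}\label{main}
Let $X$ be a projective variety of dimension $n\ge 2$ with canonical
singularities and with $K_X$ ample and Cartier. Let $U\subset X$ be an
open set whose points have multiplicity at most $\mu$ and embedding
dimension at most $\nu$. Put $C=10^6$. Then $|rK_X|$ separates points
and tangent vectors on $U$ in each of the following cases:
\begin{enumerate}
\item $r\ge Cn\log(n\mu)$;
\item $r\ge Cn\log n$ and $\nu\le 2n$ (one can take $\nu=2n$ if $U$ is
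a local complete intersection);
\item $r\ge Cn\cdot\log\nu\cdot\log\log(8n)$;
\item $r\ge Cn^2$.
\end{enumerate}
In particular, if $U=X$, then $\Phi_r$ is a closed embedding.
\end{thm}

\begin{exmp}
The factor $n$ in (1)--(3) is necessary. Let $f:X\to\bP^n$ be the
double cover branched along a smooth hypersurface of degree $2n+4$.
Then $K_X=f^*\OO(1)$ and $f_*\OO_X=\OO\oplus\OO(-n-2)$. So $\Phi_r$
factors through $f$ for $r\le n+1$.
\end{exmp}

Fujita's very ampleness conjecture predicts the bound $n+3$ for smooth
$X$. We do not reach a linear bound. We have also made no effort to
reduce $C$, so the interest of the theorem is in the order of growth.

Theorem \ref{main} is a special case of Theorem \ref{jets}, which gives
jets of any order for adjoint divisors on klt pairs and for direct
images. Another special case concerns a question of Popa and Schnell
\cite{PS}.

\begin{cor}\label{direct}
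Let $f:Y\to X$ be a surjective morphism of smooth projective varieties,
with $\dim X=n\ge 2$. Let $L$ be an ample divisor such that $nL-K_X$ is
nef. Then $f_*\omega_Y\otimes\OO_X(rL)$ is globally generated for
$r\ge 10^6\,n\log n$.
\end{cor}

The hypothesis on $L$ holds for every ample $L$ if $-K_X$ is nef, and
for $L=K_X$ if $K_X$ is ample.

The main ingredient is a lower bound for the restriction of an adjoint
system to an {\it arbitrary} subvariety $W$. Denote by $h^0(X|W,H)$ the
rank of $H^0(X,H)\to H^0(W,H_{|W})$.

\begin{thm}\label{restriction}
Let $(X,\Delta)$ be a projective klt pair of dimension $n$. Let $L$ and
$H$ be Cartier divisors such that $L$ is ample and
$H-(K_X+\Delta)-mL$ is nef for some $m>2400n$. Then every subvariety
$W\subset X$ of dimension $d\ge 1$ satisfies
$$h^0(X|W,H)>\frac12\Big(\frac{m}{2400\,d}\Big)^d.$$
\end{thm}

For a linear subspace of $\bP^n$ and $H=K_{\bP^n}+\OO(m)$, the left
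side is at most $(em/d)^d$. So only the constants can be improved.

\begin{setup}{\bf Reduction to canonical models.}
Let $Y$ be a Gorenstein minimal $n$-fold of general type. By the base
point free theorem \cite{K-M}, all large multiples of $K_Y$ are
pulled back from Cartier divisors on the canonical model $X$. So $K_X$
is Cartier, and $H^0(Y,rK_Y)=H^0(X,rK_X)$. Thus Theorem \ref{main}
says when the $r$-canonical image of $Y$ is its canonical model.
\end{setup}

\begin{setup}{\bf The method and its sources.}
Theorem \ref{restriction} is proved in Section 3. We construct a
boundary which is not log canonical at many given points of $W$, but is
log canonical at its generic point. It is a weighted version of the
basis type divisors of K-stability (see \cite{BJ}), found by minimizing
an exponential functional of the kind used in \cite{HL}. As far as we
know, the idea of applying such a minimization to adjoint systems
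belongs to the proof of Fujita's freeness conjecture \cite{OAI}, and we
claim no originality for it. No result of that paper is used here. We
merge valuations by the summation formula, as in Xu and Zhuang
\cite{XZ}, and specialize general points as in \cite{AS}. The estimate
for many points comes from Petridis' proof \cite{Pe} of Pl\"unnecke's
inequality.

In Section 4 we compare the number of sections on $W$ with the number
of jets at a point, as Siu did in \cite{Siu}. This gives a section,
non-zero on $W$, whose order of vanishing on $W$ grows with $\dim W$.
We then lower the dimension of $W$ while following a deficit, in the
manner of Ein and Lazarsfeld \cite{E-L} and Helmke \cite{Hel}. The
total cost is a harmonic sum, which explains the logarithm.
\end{setup}

\section{\bf Notation, multiplier sheaves and set up}

The ground field is $\CC$, and $e$ is the base of the natural
logarithm. From now on $(X,\Delta)$ is a projective klt pair of
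dimension $n$, with $\Delta$ an effective $\QQ$-divisor. Subvarieties
are closed and irreducible. For a closed set $Z$, we write $I_Z$ for
its radical ideal sheaf; thus $I_X=0$.

\begin{setup}\label{ideals}
An {\it $\RR$-ideal} is a formal product $\Theta=\prod\fa_j^{x_j}$ of
finitely many non-zero ideal sheaves on $X$, with real exponents
$x_j\ge0$. Let $L$ be an ample Cartier divisor. We say that $\Theta$
has {\it $L$-degree at most $c$} if $\sum x_jk_j\le c$ for some
integers $k_j\ge 0$ such that each $\fa_j\otimes\OO_X(k_jL)$ is
globally generated.

For a valuation $u$ we write
$A_\Theta(u)=A_{X,\Delta}(u)-\sum x_ju(\fa_j)$ for the log discrepancy.
We call $\Theta$ lc or klt at a point if $(X,\Delta,\Theta)$ is so, and
write $\JJ(\Theta)$ for the multiplier ideal of this triple (see
\cite{Laz}, Chapter 9). If $\Theta$ is lc at a point, then
$\Theta^{1-\eps}$ is klt there for $0<\eps\le1$.

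Suppose that $\Theta$ is lc at the generic point of a subvariety $W$.
We denote by $d_W(\Theta)$ the smallest dimension of an lc center
containing $W$. Here $X$ itself counts as an lc center, namely that of
the trivial valuation.
\end{setup}

\begin{setup}\label{families}
Let non-zero ideals $\fa_1,\dots,\fa_p$ vary in an algebraic family,
and fix $\Theta$ and $W$. The parameter space has a finite
stratification admitting simultaneous log resolutions. Hence the
polyhedron
$$\Big\{x\in\RR_{\ge0}^p:\ \Theta\cdot\textstyle\prod\fa_j^{x_j}
\text{ is lc at the generic point of }W\Big\}$$
takes only finitely many values. For fixed $x$, the log canonical
threshold of $\Theta\cdot\prod\fa_j^{x_j}$ at $y\in X$ also takes
finitely many values. It is lower semicontinuous in $y$ and the
parameter, by inversion of adjunction (\cite{K-M}, Theorem 5.50; see
also \cite{Ko3}, Section 8). So failing to be lc at $y$ is a closed
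condition on $y$ and the parameter.
\end{setup}

\begin{setup}\label{sheaves}
Let $\pi:Y\to X$ be a surjective morphism from a smooth projective
variety. Let $P$ be a divisor on $Y$ with
$$P\sim_\QQ K_Y+B+\pi^*N,$$
where $B$ is a simple normal crossing $\QQ$-divisor with coefficients
in $[0,1)$ and $N$ is a $\QQ$-Cartier $\QQ$-divisor on $X$. We call
$\FF=\pi_*\OO_Y(P)$ an {\it adjoint sheaf with twist $N$}. For an
$\RR$-ideal $\Theta$ we put
$$\FF(\Theta)=\pi_*\big(\OO_Y(P)\otimes\JJ(Y,B,\Theta\cdot\OO_Y)\big)
\subset\FF.$$

There are two main examples. If $M$ is a Cartier divisor on $X$, then
$\OO_X(M)$ is an adjoint sheaf with twist $M-(K_X+\Delta)$. Indeed,
take a log resolution with $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$ and put
$P=\pi^*M-\rounddown{\Delta_Y}$. In this case
$\FF(\Theta)=\JJ(\Theta)\otimes\OO_X(M)$. Secondly, for any $\pi$ as
above, $\pi_*\omega_Y\otimes\OO_X(M)$ is an adjoint sheaf with twist
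$M$.

On a log resolution $\pi':Y'\to Y\to X$ one has
$\FF(\Theta)=\pi'_*\LL_\Theta$, where $\LL_\Theta$ is the line bundle
occurring in the definition of the multiplier ideal. Increase the
exponents slightly to rational numbers and replace the ideals by
general divisors. Then Koll\'ar's theorems (\cite{Ko2}, 10.15 and
10.19) give the following:

(1) $R^1\pi'_*\LL_\Theta$ is torsion free;

(2) $H^1(X,\FF(\Theta))=0$ if $\Theta$ has $L$-degree at most $c$ and
$N-cL$ is ample.
\end{setup}

For multiplier ideals, the next lemma is the summation formula of
Musta\c t\u a \cite{Mu}, Takagi \cite{Ta}, and Jow and Miller
\cite{JM}. Musta\c t\u a's argument works for adjoint sheaves.

\begin{lem}\label{sum}
For non-zero ideals $\fa_1,\dots,\fa_p$ and $t\ge0$,
$$\FF\big(\Theta\cdot(\fa_1+\dots+\fa_p)^t\big)\subset
\sum_{t_1+\dots+t_p=t}\FF\big(\Theta\cdot\fa_1^{t_1}\cdots
\fa_p^{t_p}\big).$$
\end{lem}

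\begin{proof}
By induction it suffices to treat two ideals $\fa$ and $\fb$. On a
suitable $Y'$, the ideals $\fa+\fb$, $\fa$, $\fb$ define divisors $E$,
$E+E_1$, $E+E_2$, with $E_1$ and $E_2$ disjoint. Let $\LL$ be the line
bundle of $\Theta\cdot(\fa+\fb)^t$. That of
$\Theta\cdot\fa^{t-\sigma}\fb^\sigma$ is $\LL(-a(\sigma)-b(\sigma))$,
where
$$a(\sigma)=\rounddown{G+(t-\sigma)E_1}-\rounddown{G},\qquad
b(\sigma)=\rounddown{G+\sigma E_2}-\rounddown{G}$$
for a fixed $\RR$-divisor $G$.

The step function $a$ is left continuous and $b$ is right continuous.
So there is a partition $0=\sigma_0<\dots<\sigma_q=t$ such that at most
one of $a_j=a(\sigma_j)$ and $b_j=b(\sigma_j)$ changes at each step.
Differences and summation give a sequence
$$0\to\bigoplus_{j=1}^q\LL(-a_{j-1}-b_j)\to
\bigoplus_{j=0}^q\LL(-a_j-b_j)\to\LL\to0.$$
It is exact. Indeed, away from $E_1$, and also away from $E_2$, the
middle summands form a chain of subsheaves whose largest member is
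$\LL$.

Each summand on the left equals one in the middle, so its $R^1\pi'_*$
is torsion free. After applying $\pi'_*$, the last map is surjective
outside the zeros of $\fa\fb$. Its cokernel is both torsion and torsion
free, hence zero.
\end{proof}

\begin{lem}\label{dominate}
Let $\Theta$ be lc at the generic point $\eta$ of $W$, and let
$\fa_1,\dots,\fa_p$ be non-zero ideals. Let $\PP$ be the polyhedron of
\ref{families}. For $c\in\RR^p_{\ge0}$ put
$h(c)=\sup_{x\in\PP}\langle c,x\rangle$. If $h(c)<\infty$, then there
is a valuation $u$, possibly trivial, which is monomial on a log
resolution, whose center contains $W$, and which satisfies
$$u(\fa_j)\ge c_j\ \text{ for all }j,\qquad A_\Theta(u)\le h(c).$$
\end{lem}

\begin{proof}
We may discard the indices with $c_j=0$. Fix a log resolution of all
the data. Let $g(c)$ be the infimum of $A_\Theta(u)$ over the
valuations whose center contains $W$ and for which $u(\fa_j)\ge c_j$
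for all $j$. It can be computed with monomial valuations along strata.
Thus it is the least of the values of finitely many linear programs. If
finite, it is attained, and it is continuous in $c\in\RR^p_{>0}$. It
is therefore enough to prove $g(c)\le h(c)$ for rational $c$.

Suppose that $h(c)<\tau<g(c)$. Choose $q>0$ with all $q/c_j$ integral,
and put $\fc=\sum\fa_j^{q/c_j}$. If the center of $u$ contains $W$ and
$u(\fc)>0$, then $A_\Theta(u)>\tau u(\fc)/q$. So
$\Theta^{1-\eps}\fc^{\tau/q}$ is klt at $\eta$ for every small
$\eps>0$. By Lemma \ref{sum}, there is $x\ge 0$ with
$\langle c,x\rangle=\tau$ such that $\Theta^{1-\eps}\prod\fa_j^{x_j}$
is klt at $\eta$. As $\eps\to0$, a subsequence of these $x$ converges
to a point of $\PP$. This contradicts $h(c)<\tau$.
\end{proof}

\section{\bf Restriction to subvarieties}

We begin with linear algebra. Let $F\supset\CC$ be a field and $M$ an
$F$-vector space. For a $\CC$-subspace $U\subset M$, let $\dim U$ be
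its dimension over $\CC$, and let $\rk U$ be the dimension over $F$ of
its $F$-span. A product of $\CC$-subspaces means the $\CC$-span of the
products. The first half of the next proof is the linear form of
Petridis' argument (\cite{Pe}; see also \cite{Lec}).

\begin{lem}\label{growth}
Let $U\subset M$ and $\Lambda\subset F$ be finite dimensional
$\CC$-subspaces. Suppose that $\dim\Lambda^d>4^d\theta$ for some
$d\ge1$ and $\theta>0$. Then there is a subspace $U^\flat\subset U$
with
$$\dim U^\flat\ge\theta\rk U^\flat,\qquad
\dim U^\flat\ge\dim U-\tfrac14\dim(\Lambda U).$$
\end{lem}

\begin{proof}
Let $\bar U\ne 0$ be a finite dimensional $\CC$-subspace of any
$F$-vector space. Choose $0\ne U_0\subset\bar U$ for which
$\alpha=\dim(\Lambda U_0)/\dim U_0$ is least. We claim that
$$\dim(D\Lambda U_0)\le\alpha\dim(DU_0)$$
for every finite dimensional $D\subset F$. Write $D=D'\oplus\CC f$, and
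let $U_1=\{v\in U_0: fv\in D'U_0\}$. Since
$f\Lambda U_1\subset D'\Lambda U_0$, induction on $\dim D$ gives
\begin{align*}
\dim(D\Lambda U_0)
&\le\dim(D'\Lambda U_0)+\dim(\Lambda U_0)-\dim(\Lambda U_1)\\
&\le\alpha\big(\dim(D'U_0)+\dim U_0-\dim U_1\big)=\alpha\dim(DU_0).
\end{align*}
This proves the claim. Applying it repeatedly, we get
\begin{equation}\label{plu}
\rk U_0\cdot\dim\Lambda^d\le\dim(\Lambda^dU_0)\le\alpha^d\dim U_0.
\end{equation}

Now choose $U^\flat\subset U$ maximizing
$\dim U^\flat-\theta\rk U^\flat$. Comparison with the zero subspace
gives the first inequality of the lemma. Let $\bar U$ be the image of
$U$ in $M/FU^\flat$. By maximality, $\dim\bar U=\dim U-\dim U^\flat$,
and each subspace $U_0\subset\bar U$ has $\dim U_0\le\theta\rk U_0$. If
$\bar U\ne0$, then (\ref{plu}) gives $\alpha>4$. So in every case
$\dim(\Lambda U)\ge\dim(\Lambda\bar U)\ge4\dim\bar U$.
\end{proof}

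\begin{prop}\label{key}
Let $L$ be an ample Cartier divisor and $W\subset X$ a subvariety,
possibly a point. Let $y_1,\dots,y_R\in W$, with $R\ge1$, and let
$\rho\ge1$. Suppose that $\Theta$ is lc at the generic point $\eta$ of
$W$ and that $i=d_W(\Theta)\ge1$. Then there is an $\RR$-ideal
$\Theta'$ of $L$-degree at most $200\,i\rho$ such that $\Theta\Theta'$
is lc at $\eta$ and one of the following holds:

{\rm(a)} $\Theta\Theta'$ fails to be lc at each of $y_1,\dots,y_R$;

{\rm(b)} $\rho^{\,d_W(\Theta\Theta')}<2R$.
\end{prop}

\begin{proof}
Let $Z\supset W$ be an lc center of $\Theta$ of dimension $i$. Fix
$k_0$ with $k_0L$ very ample. Fix a section of $k_0L$ which does not
vanish at $\eta$, and use its powers to regard sections as rational
functions. All degrees $k$ below are multiples of $k_0$, so large that
$I_Z\otimes\OO_X(kL)$ is globally generated. Put
$$V_k=H^0(X,kL)/H^0(X,I_Z\otimes\OO_X(kL)),$$
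so that $\dim V_k=O(k^i)$. For $0\ne s\in V_k$, let $\fa_s$ be the
ideal generated by $I_Z$ and a lift of $s$. It has $L$-degree at most
$k$.

\medskip
{\bf Step 1.} {\it A minimization problem.}

Let $\bs=(s_j)$ be a basis of $V_k$. Let $\PP_\bs$ and $h_\bs$ be the
polyhedron and the function attached to the ideals $\fa_{s_j}$ in Lemma
\ref{dominate}. For $T>0$ and a vector $c=(c_j)\ge0$, put
$$G_T(\bs,c)=\log\sum_je^{-c_j}+\frac{h_\bs(c)}{T},\qquad
g(k,T)=\inf_{\bs,c}G_T(\bs,c).$$
Some $s_j$ does not vanish at $\eta$, and $h_\bs(c)<\infty$ forces
$c_j=0$ for that $j$. Together with the choice $c=0$, this gives
\begin{equation}\label{bounds}
0\le g(k,T)\le\log\dim V_k.
\end{equation}
No lc center containing $W$ is a proper subset of $Z$. Hence $\PP_\bs$
contains a neighborhood of $0$ in the positive orthant, and $h_\bs(c)$
tends to infinity with $c$. By \ref{families}, only finitely many
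functions $h_\bs$ occur. So the infimum is attained.

\medskip
{\bf Step 2.} {\it The choice of $k$ and $T$.}

Set $t=49(i+1)\rho$. Let $b$ run through the numbers $2^l(i+1)k_0$. By
(\ref{bounds}), $0\le g(b,t/b)\le i\log b+O(1)$. So there are
arbitrarily large $b$ with
$$g(2b,t/2b)-g(b,t/b)\le(i+1)\log2.$$
Fix such a $b$, large in terms of $n$, $k_0$ and $\rho$. Put $T=t/b$
and $k'=b/(i+1)$. Since $g(2b,T)\le g(2b,T/2)$, one of the $i+1$
numbers $k=b+k',b+2k',\dots,2b$ satisfies
\begin{equation}\label{slow}
g(k,T)-g(k-k',T)\le\log2.
\end{equation}
We fix this $k$.

\medskip
{\bf Step 3.} {\it The minimizing valuation.}

Let $(\bs^0,c^0)$ attain $g(k,T)$. Apply Lemma \ref{dominate} to the
ideals $\fa_{s_j^0}$ with weights $c_j^0$. If $Z\ne X$, include also
the ideal $I_Z$, with a weight larger than every $c_j^0$. This does not
change the value of $h$, because $\Theta I_Z^x$ is not lc at $\eta$ for
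any $x>0$. We obtain a monomial valuation $u$ with center
$Z'\supset W$ such that
$$u(\fa_{s^0_j})\ge c_j^0,\qquad u(I_Z)>\max_jc_j^0,\qquad
A_\Theta(u)\le h_{\bs^0}(c^0).$$

The function $s\mapsto u(\fa_s)$ defines a decreasing filtration of
$V_k$. Call a basis {\it adapted} if every step of the filtration is
spanned by a part of it. Let $\bs$ be any adapted basis, and put
$c_j=u(\fa_{s_j})$. After reordering, $c_j\ge c_j^0$ for all $j$. Also
$h_\bs(c)\le A_\Theta(u)$, by the definition of $\PP_\bs$. So
$(\bs,c)$ is again a minimizer, and
$$c=c^0,\qquad h_\bs(c)=A_\Theta(u).$$
In particular $u(\fa_s)<u(I_Z)$ for all $0\ne s\in V_k$. Thus the value
$u(s)$ and the leading form of $s$ do not depend on the lift.

Put
$$E=\sum_je^{-c_j},\qquad p_j=e^{-c_j}/E,\qquad
\Theta_\bs=\prod_j\fa_{s_j}^{Tp_j}.$$
The $L$-degree of $\Theta_\bs$ is at most $Tk\le2t\le200\,i\rho$. Let
$w$ be a valuation whose center contains $W$, and let
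$c'_j=w(\fa_{s_j})$. Then
$h_\bs(c+\sigma c')\le h_\bs(c)+\sigma A_\Theta(w)$ for $\sigma\ge0$.
Minimality gives $T\langle p,c'\rangle\le A_\Theta(w)$. Varying $c$ by
scalar multiples gives $T\langle p,c\rangle=h_\bs(c)$. So, for {\it
every} adapted basis,
\begin{equation}\label{balanced}
\Theta\Theta_\bs\text{ is lc at }\eta,\qquad
A_{\Theta\Theta_\bs}(u)=0.
\end{equation}

Thus $Z'$ is an lc center of $\Theta\Theta_\bs$. Let $d=\dim Z'$. If
$\rho^d<2R$, then (b) holds with $\Theta'=\Theta_\bs$. From now on
assume $\rho^d\ge2R$, so that $d\ge1$. We shall find an adapted basis
for which (a) holds.

\medskip
{\bf Step 4.} {\it Leading forms which vanish at many points.}

The valuation $u$ is monomial along a stratum $S$ of a log resolution,
and $S$ dominates $Z'$. It has positive weights on local equations
$x_1,\dots,x_l$ of $S$. Leading forms lie in the weighted polynomial
ring $\CC(S)[x_1,\dots,x_l]$. Its graded pieces are vector spaces over
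$F=\CC(Z')$.

Let $U'_\lambda\subset U_\lambda$ be the spaces of leading forms of
weight $\lambda$ of $V_{k-k'}\subset V_k$. Then
$E=\sum e^{-\lambda}\dim U_\lambda$. Put
$E'=\sum e^{-\lambda}\dim U'_\lambda$. An adapted basis of $V_{k-k'}$
gives $g(k-k',T)\le\log E'+A_\Theta(u)/T$. So (\ref{slow}) implies
$E'\ge E/2$.

Let $\Lambda\subset F$ be the image of $H^0(X,k'L)$. Then
$\Lambda U'_\lambda\subset U_\lambda$. In the embedding by $k_0L$, the
variety $Z'$ has degree at least $k_0^d$. Projection onto a
hypersurface shows that its Hilbert function in degree $j\ge k_0^d$ is
at least $k_0^d(j-k_0^d)^d/d!$. As $b$ is large, this gives
$$\dim\Lambda^d\ge\frac{(dk'-k_0^{d+1})^d}{d!}>4^d\theta,\qquad
\text{where }\theta=\frac{(dk'/5)^d}{d!}.$$
By Lemma \ref{growth}, there are subspaces
$U^\flat_\lambda\subset U'_\lambda$ with
$\dim U^\flat_\lambda\ge\theta\rk U^\flat_\lambda$ and
$$\sum_\lambda e^{-\lambda}\dim U^\flat_\lambda\ge E'-E/4\ge E/4.$$

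Choose an $F$-basis of each $FU^\flat_\lambda$. The coordinates of the
elements of the $U^\flat_\lambda$ are regular on a dense smooth open
set $Z^\circ\subset Z'$. Put $q=\roundup{dk'/(6\rho)}$, and take any
points $z_1,\dots,z_R\in Z^\circ$. Let
$U^\sharp_\lambda\subset U^\flat_\lambda$ consist of the elements whose
coordinates all vanish to order at least $q$ at each of these points.
As $b$ is large, $q+d\le dk'/(5\rho)$. So the number of conditions is
at most
$$R\,\frac{(q+d)^d}{d!}\,\rk U^\flat_\lambda
\le\frac{R\theta}{\rho^d}\,\rk U^\flat_\lambda
\le\frac12\dim U^\flat_\lambda.$$
Choose an adapted basis $\bs$ whose leading forms include a basis of
each $U^\sharp_\lambda$. Let $J$ be the set of the corresponding
indices. Then
\begin{equation}\label{eighth}
\sum_{j\in J}p_j\ge\frac18.
\end{equation}

\medskip
{\bf Step 5.} {\it Specialization.}

After shrinking $Z^\circ$, we may assume that the section trivializing
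$k_0L$ has no zero on it, and that over every $z\in Z^\circ$ there is a
point $\zeta\in S$ with the following properties. It lies on no smaller
stratum, the map $S\to Z'$ is smooth at $\zeta$, and the chosen
$F$-bases have regular coefficients at $\zeta$. This shrinking does not
depend on $z_1,\dots,z_R$.

Let $z$ be one of $z_1,\dots,z_R$. Lift local parameters of $Z'$ at $z$
to functions $t_1,\dots,t_d$ on $X$. Then $x_1,\dots,x_l,t_1,\dots,t_d$
are part of a coordinate system at $\zeta$. Let $u_\sigma$ be the
monomial valuation which has the weights of $u$ on $x_1,\dots,x_l$ and
weight $\sigma>0$ on $t_1,\dots,t_d$. Its center on $X$ is $z$, and
$$A_\Theta(u_\sigma)=A_\Theta(u)+d\sigma.$$
We have $u_\sigma(\fa_{s_j})\ge c_j$ for all $j$. For $j\in J$, the
coefficients of the leading form of $s_j$ lie in $(t_1,\dots,t_d)^q$.
Its other terms, and all elements of $I_Z$, have $u$-value greater than
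$c_j$. So $u_\sigma(\fa_{s_j})\ge c_j+q\sigma$ for small $\sigma$. By
(\ref{balanced}) and (\ref{eighth}),
$$A_{\Theta\Theta_\bs}(u_\sigma)\le\sigma\Big(d-\frac{Tq}{8}\Big)
\le\sigma d\Big(1-\frac{49}{48}\Big)<0.$$
Thus $\Theta\Theta_\bs$ fails to be lc at each of $z_1,\dots,z_R$.

Fix a Hermitian inner product on $V_k$. Order $\bs$ by decreasing
$c_j$, putting the indices in $J$ first among those of equal value. The
Gram-Schmidt process preserves all the properties of $\bs$ used above.
So we may take $\bs$ orthonormal. Since $W\subset Z'$, we can let
$(z_1,\dots,z_R)$ tend to $(y_1,\dots,y_R)$ in the classical topology.
A subsequence of the bases converges to an orthonormal basis
$\bs^\infty$, which is again adapted. By \ref{families},
$\Theta\Theta_{\bs^\infty}$ fails to be lc at each of $y_1,\dots,y_R$.
By (\ref{balanced}), it is lc at $\eta$. This is (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{restriction}]
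Let $R=\rounddown{\frac12(m/2400d)^d}$, and suppose that
$h^0(X|W,H)\le R$. Choose $y_1,\dots,y_R\in W$ such that every section
of $H$ vanishing at these points vanishes on $W$.

We first construct an $\RR$-ideal $\Theta$ which is lc at the generic
point of $W$ and is not lc at any $y_j$. If $R=0$, take the trivial
one. Otherwise put $\rho=(2R)^{1/d}$, so that $d\rho\le m/2400$. Start
from the trivial $\RR$-ideal and apply Proposition \ref{key}
repeatedly. When $d_W(\Theta)=i$, use the parameter
$\rho_i=\rho^{\min(1,2d/i)}$. In case (b), the new value $i'$ of $d_W$
satisfies $d\le i'<\max(d,i/2)$, so $i'<i/2$. Hence case (a) occurs
after finitely many steps.

Let us estimate $\sum i\rho_i$ over the values of $i$ which occur. We
have $\sum i\le2n$. We use the inequality $a^x\le1+xa$ for $a\ge 1$ and
$0\le x\le1$. At most two values have $i<4d$, and for them
$i\rho_i\le i+2d\rho$. If $i\ge4d$, then
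$$i\rho_i=i(\sqrt\rho)^{4d/i}\le i+4d\sqrt\rho.$$
If such values occur, their number is at most
$\log_2(n/2d)\le\sqrt{n/d}$. Therefore
$$\sum i\rho_i\le2n+4d\rho+4\sqrt{nd\rho}\le4n+6d\rho.$$
So $\Theta$ has $L$-degree at most $800n+m/2$.

Choose a point $y_0\in W$ at which $\Theta$ is lc. If $\{y_0\}$ is not
an lc center, apply Proposition \ref{key} to the subvariety $\{y_0\}$,
the single point $y_0$, and the parameter $2$. Case (a) is impossible.
Case (b) says that $\{y_0\}$ is an lc center of the new $\RR$-ideal,
which we again call $\Theta$. Its $L$-degree is at most $1200n+m/2<m$.

Take $0<\eps\ll\eps'\ll1$. The ideal $\JJ_1=\JJ(\Theta^{1-\eps})$ is
trivial at $y_0$ and non-trivial at $y_1,\dots,y_R$. The ideal
$\JJ_2=\JJ(\Theta^{1-\eps}\fm_{y_0}^{\eps'})$ is non-trivial at $y_0$
and equals $\JJ_1$ elsewhere. By \ref{sheaves}(2),
$H^1(X,\JJ_2\otimes\OO_X(H))=0$. So $\JJ_1\otimes\OO_X(H)$ has a
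section which is non-zero at $y_0$. It vanishes at $y_1,\dots,y_R$ but
not on $W$, a contradiction.
\end{proof}

\section{\bf Embeddings via restricted systems}

In this section $L$ is an ample Cartier divisor, and $H$ is a Cartier
divisor such that
$$H-(K_X+\Delta)-27000\,nL\quad\text{is nef}.$$
By the cone theorem $K_X+\Delta+2nL$ is nef, so $H$ is ample. Since
$27000>2400\cdot4e$, Theorem \ref{restriction} gives
\begin{equation}\label{count}
h^0(X|Z,H)>2(en/d)^d
\end{equation}
for every subvariety $Z$ of dimension $d\ge1$.

\begin{setup}\label{S}
Let $\Sigma\subset X$ consist of one or two points, and put
$\fm=I_\Sigma$. For $1\le d\le n$, let $\kappa(d)$ be the largest
integer $k$ with
$$\length(\OO_X/\fm^k)\le2(en/d)^d.$$
Then $\kappa(d)\ge1$, and $\kappa$ is non-decreasing. We set
$$S(\Sigma)=\sum_{d=1}^n\frac1{\kappa(d)}.$$
This number depends only on $n$ and on the Hilbert-Samuel functions of
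$X$ at the points of $\Sigma$.
\end{setup}

\begin{thm}\label{jets}
Let $\FF$ be an adjoint sheaf with twist $N$, and let $l\ge0$ be an
integer. Suppose that $N-aH$ is nef for some $a>l+S(\Sigma)$. Then
$$H^0(X,\FF)\longrightarrow\FF/\fm^{l+1}\FF$$
is surjective.
\end{thm}

\begin{proof}
Let $\varphi$ be a non-zero linear form on the finite dimensional space
$\FF/\fm^{l+1}\FF$. We must show that it is non-zero on $H^0(X,\FF)$.
Say that an $\RR$-ideal $\Theta$ {\it kills} $\varphi$ if $\varphi$
vanishes on the stalks of $\FF(\Theta)$ along $\Sigma$. This property
depends only on $\Theta$ near $\Sigma$. It persists if exponents are
increased or ideals are made smaller.

Let $Z\subset X$ be closed, $c\ge0$ and $\delta\in[0,\infty]$. Call
$(Z,c,\delta)$ {\it admissible} if, for every $\eps>0$, there is an
$\RR$-ideal $\Theta_\eps$ of $H$-degree at most $c+\eps$ such that:

(i) $\Theta_\eps$ does not kill $\varphi$;

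(ii) $\Theta_\eps I_Z^\eps$ kills $\varphi$;

(iii) $\Theta_\eps\fm^{\delta+\eps}$ kills $\varphi$.

\noindent
We omit (ii) if $Z=X$, and (iii) if $\delta=\infty$. It is enough to
check these conditions for a sequence of $\eps$ tending to $0$. The
triple $(X,0,\infty)$ is admissible. By (i) and (ii), the set $Z$ of an
admissible triple is non-empty.

\begin{claim}\label{component}
If $(Z,c,\delta)$ is admissible, then so is $(Z',c,\delta)$ for some
irreducible component $Z'$ of $Z$.
\end{claim}

\begin{proof}
Suppose that $Z=Z_1\cup Z_2$ with both parts proper. As
$I_{Z_1}I_{Z_2}\subset I_Z$, the $\RR$-ideal
$\Theta_\eps I_{Z_1}^\eps I_{Z_2}^\eps$ kills $\varphi$. If
$\Theta_\eps I_{Z_1}^\eps$ kills $\varphi$, use $\Theta_\eps$ for
$Z_1$. If it does not, use $\Theta_\eps I_{Z_1}^\eps$ for $Z_2$; the
degree increases by $O(\eps)$. One of these cases occurs for
arbitrarily small $\eps$. Now induct on the number of components.
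\end{proof}

\begin{claim}\label{deficit}
If $(Z,c,\delta)$ is admissible and $Z$ is irreducible of dimension
$d\ge1$, then $(Z,c,\min(\delta,d+l))$ is admissible.
\end{claim}

\begin{proof}
Near $\Sigma$, choose non-zero $f_1,\dots,f_d\in\fm$ which generate a
reduction of $\fm\OO_Z$, and let $\fq=(f_1,\dots,f_d)$. If
$\sum t_j\ge d+l$, then $\sum\rounddown{t_j}\ge l+1$. So Lemma
\ref{sum} gives $\FF(\Theta\fq^{d+l})\subset\fm^{l+1}\FF$ near
$\Sigma$, for every $\Theta$.

There is an integer $j$ with $\fm^{p+j}\subset\fq^p+I_Z$ near $\Sigma$
for all $p$. Given $t>d+l$, choose $p$ so that $\tau=t/(p+j)$ satisfies
$p\tau>d+l$. For $Z=X$ this already shows that $\Theta_\eps\fm^t$ kills
$\varphi$. Otherwise Lemma \ref{sum} gives
$$\FF(\Theta_\eps\fm^t)\subset\sum_{0\le\sigma\le\tau}
\FF\big(\Theta_\eps\,\fq^{p(\tau-\sigma)}I_Z^\sigma\big).$$
The form $\varphi$ vanishes on the terms with $\sigma\ge\eps$, by (ii).
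It vanishes on the others once $p(\tau-\eps)\ge d+l$. So
$\Theta_\eps\fm^t$ kills $\varphi$ for all small $\eps$. As $t>d+l$ was
arbitrary, the claim follows.
\end{proof}

\begin{claim}\label{cut}
Let $(Z,c,\delta)$ be admissible, with $\delta<\infty$ and $Z$
irreducible of dimension $d\ge1$. Then there are a closed set
$Z'\subsetneq Z$ and a number $\delta'\in[0,\delta]$ such that
$$\Big(Z',\ c+\frac{\delta-\delta'}{\kappa(d)},\ \delta'\Big)$$
is admissible.
\end{claim}

\begin{proof}
Put $k=\kappa(d)$. By (\ref{count}), there is a section $s\in H^0(X,H)$
whose restriction to $Z$ is non-zero and lies in $\fm^k\OO_Z(H)$.
Choose $p\ge1$ with $I_Z\otimes\OO_X(pH)$ globally generated. Put
$\fa=(s^p)+I_Z$, and let $Z'\subsetneq Z$ be its zero set. Then $\fa$
has $H$-degree at most $p$, and
$$I_{Z'}^j\subset\fa\subset\fm^{pk}+I_Z$$
for some $j$. As in the previous proof, Lemma \ref{sum}, (ii) and (iii)
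show that, for $\tau,\beta\ge0$,
\begin{equation}\label{trade}
\Theta_\eps\,\fa^\tau\fm^\beta\text{ kills }\varphi\quad
\text{if}\quad\beta+pk(\tau-\eps)\ge\delta+\eps.
\end{equation}

Let $\tau_\eps$ be the infimum of those $\tau$ for which
$\Theta_\eps\fa^\tau$ kills $\varphi$. By (\ref{trade}),
$p\tau_\eps\le\delta/k+O(\eps)$. Pass to a sequence $\eps\to0$ along
which $p\tau_\eps$ tends to some $\gamma\in[0,\delta/k]$. Put
$$\delta'=\delta-k\gamma,\qquad
\Theta'_\eps=\Theta_\eps\,\fa^{\max(0,\tau_\eps-\eps)}.$$
Then $\Theta'_\eps$ has $H$-degree at most $c+\gamma+o(1)$ and does not
kill $\varphi$. On the other hand $\Theta'_\eps\fa^{2\eps}$ kills
$\varphi$, hence so does $\Theta'_\eps I_{Z'}^{2j\eps}$. By
(\ref{trade}), $\Theta'_\eps\fm^{\delta'+o(1)}$ kills $\varphi$ too.
\end{proof}

Start from $(X,0,\infty)$ and apply Claims \ref{deficit}, \ref{cut} and
\ref{component} in turn. The dimension drops at each round. So we reach
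an admissible triple $(Z,c,\delta)$ in which $Z$ is a point and
$$c=\sum_j\frac{\delta_j-\delta'_j}{\kappa(d_j)}.$$
Here $1\le d_j\le n$ and $\delta_j\le d_j+l$, and the intervals
$[\delta'_j,\delta_j]$ have disjoint interiors. Since $\kappa$ is
non-decreasing,
$$c\le\int_0^{n+l}\frac{dx}{\kappa(\max(1,\roundup{x-l}))}
\le l+S(\Sigma)<a.$$

For small $\eps$, \ref{sheaves}(2) now gives
$H^1(X,\FF(\Theta_\eps I_Z^\eps))=0$. So $H^0(X,\FF(\Theta_\eps))$ maps
onto $\FF(\Theta_\eps)/\FF(\Theta_\eps I_Z^\eps)$, a sheaf supported at
the point $Z$. By (i) and (ii), $\varphi$ induces a non-zero linear
form on this quotient. Hence $\varphi$ is non-zero on $H^0(X,\FF)$.
\end{proof}

It remains to estimate $S(\Sigma)$.

\begin{lem}\label{estimate}
Suppose that the points of $\Sigma$ have multiplicity at most $\mu$ and
embedding dimension at most $\nu$. Then:
\begin{enumerate}
\item $S(\Sigma)\le2\log\mu+7(1+\log n)$;
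\item $S(\Sigma)\le3(1+\log n)$ if $\nu\le2n$;
\item $S(\Sigma)\le\log(\nu+1)\,\big(1+\log\log(en)\big)$;
\item $S(\Sigma)\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (4) holds because $\kappa\ge1$. For the others we use
$\binom{q+j}{j}\le\big(e(q+x)/x\big)^x$ for $0\le j\le x$; the right
side is increasing in $x>0$.

(1) A klt variety is Cohen-Macaulay. So a minimal reduction of the
maximal ideal gives $\length(\OO_X/\fm^{j+1})\le2\mu\binom{n+j}{j}$.
Suppose that $d\ge2\log\mu$, and let $j=\rounddown{d/7}$. Then
$\mu\le(en/d)^{d/2}$. Since $8<e^{5/2}$, we also have
$$\binom{n+j}{j}\le(8en/d)^{d/7}\le(en/d)^{d/2}.$$
So $\kappa(d)>d/7$. The remaining $d$ contribute at most $2\log\mu$ to
$S(\Sigma)$.

(2) We have $\length(\OO_X/\fm^{j+1})\le2\binom{\nu+j}{j}$. For
$j=\rounddown{d/3}$ this is at most $2(7en/d)^{d/3}\le2(en/d)^d$,
since $7<e^2$. So $\kappa(d)>d/3$.

(3) As $\binom{\nu+j}{j}\le(\nu+1)^j$, we get
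\begin{equation}\label{kappa}
\kappa(d)\ge\frac{d\log(en/d)}{\log(\nu+1)}.
\end{equation}
The function $x\log(en/x)$ increases on $[1,n]$. Hence
$$\sum_{d=1}^n\frac1{d\log(en/d)}\le1+\int_1^n\frac{dx}{x\log(en/x)}
=1+\log\log(en),$$
which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\Delta=0$, $L=K_X$ and $H=(27000n+1)K_X$. The sheaf $\OO_X(rK_X)$
is an adjoint sheaf with twist $(r-1)K_X$. Let $\Sigma\subset U$
consist of one or two points. By Theorem \ref{jets} with $l=1$, the
system $|rK_X|$ separates 1-jets along $\Sigma$ as soon as
\begin{equation}\label{final}
r>1+(27000n+1)\big(1+S(\Sigma)\big).
\end{equation}
For $n\ge2$, the four parts of Lemma \ref{estimate} bound $1+S(\Sigma)$
by
$$19\log(n\mu),\qquad 9\log n,\qquad 5\log\nu\cdot\log\log(8n),
\qquad 2n$$
respectively. So (\ref{final}) holds in each of the four cases.

Finally, suppose that $X$ is a local complete intersection at $x$, of
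embedding dimension $n+c$. Its $c$ equations in a minimal smooth
embedding vanish to order at least 2. By inversion of adjunction
\cite{E-M}, the minimal log discrepancy of $X$ at $x$ is at most
$(n+c)-2c$. It is positive, so $n+c<2n$, as asserted in (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{direct}]
Take $\Delta=0$ and $H=27001\,nL$. The sheaf
$f_*\omega_Y\otimes\OO_X(rL)$ is an adjoint sheaf with twist $rL$. For
a point $\Sigma$, Lemma \ref{estimate}(2) gives
$27001\,n\,S(\Sigma)<r$. Apply Theorem \ref{jets} with $l=0$ and
Nakayama's lemma.
\end{proof}

\begin{rem}
By (\ref{kappa}), $S(\Sigma)\le\sum_{d}\min\big(1,\log(\nu+1)/d\big)$.
This is $o(n)$ whenever $\log\nu=o(n)$. So (\ref{final}) gives
embeddings in degree $o(n^2)$ for any sequence of Gorenstein canonical
models whose embedding dimensions grow subexponentially in $n$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AS} U. Angehrn and Y.-T. Siu, {\it Effective freeness and
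point separation for adjoint bundles}, Invent. Math. {\bf 122} (1995),
291--308.

\bibitem{BJ} H. Blum and M. Jonsson, {\it Thresholds, valuations, and
K-stability}, Adv. Math. {\bf 365} (2020), 107062.

\bibitem{Bom} E. Bombieri, {\it Canonical models of surfaces of general
type}, Publ. Math. IH\'ES {\bf 42} (1973), 171--219.

\bibitem{CCZ} J. A. Chen, M. Chen and D.-Q. Zhang, {\it The 5-canonical
system on 3-folds of general type}, J. Reine Angew. Math. {\bf 603}
(2007), 165--181.

\bibitem{De} J.-P. Demailly, {\it Effective bounds for very ample line
bundles}, Invent. Math. {\bf 124} (1996), 243--261.

\bibitem{E-L} L. Ein and R. Lazarsfeld, {\it Global generation of
pluricanonical and adjoint linear series on smooth projective
threefolds}, J. Amer. Math. Soc. {\bf 6} (1993), 875--903.

\bibitem{E-M} L. Ein and M. Musta\c t\u a, {\it Inversion of adjunction
for local complete intersection varieties}, Amer. J. Math. {\bf 126}
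(2004), 1355--1365.

\bibitem{Han} Jingjun Han, {\it A linear bound for Fujita's freeness
conjecture}, arXiv:2609.01574.

\bibitem{HL} Jiyuan Han and C. Li, {\it Algebraic uniqueness of
K\"ahler-Ricci flow limits and optimal degenerations of Fano
varieties}, Geom. Topol. {\bf 28} (2024), 539--592.

\bibitem{Hei} G. Heier, {\it Effective freeness of adjoint line
bundles}, Doc. Math. {\bf 7} (2002), 31--42.

\bibitem{Hel} S. Helmke, {\it On Fujita's conjecture}, Duke Math. J.
{\bf 88} (1997), 201--216.

\bibitem{JM} S.-Y. Jow and E. Miller, {\it Multiplier ideals of sums
via cellular resolutions}, Math. Res. Lett. {\bf 15} (2008), 359--373.

\bibitem{Ko1} J. Koll\'ar, {\it Effective base point freeness}, Math.
Ann. {\bf 296} (1993), 595--605.

\bibitem{Ko2} J. Koll\'ar, {\it Shafarevich maps and automorphic
forms}, Princeton University Press, 1995.

\bibitem{Ko3} J. Koll\'ar, {\it Singularities of pairs}, Algebraic
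geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. {\bf 62}, Part 1,
1997, 221--287.

\bibitem{K-M} J. Koll\'ar and S. Mori, {\it Birational geometry of
algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Laz} R. Lazarsfeld, {\it Positivity in algebraic geometry II},
Springer, 2004.

\bibitem{Lec} C. Lecouvey, {\it Pl\"unnecke and Kneser type theorems
for dimension estimates}, Combinatorica {\bf 34} (2014), 331--358.

\bibitem{Mu} M. Musta\c t\u a, {\it The multiplier ideals of a sum of
ideals}, Trans. Amer. Math. Soc. {\bf 354} (2002), 205--217.

\bibitem{OAI} OpenAI, {\it Fujita's freeness conjecture}, preprint,
September 2026, github.com/openai/math.

\bibitem{Pe} G. Petridis, {\it New proofs of Pl\"unnecke-type estimates
for product sets in groups}, Combinatorica {\bf 32} (2012), 721--733.

\bibitem{PS} M. Popa and C. Schnell, {\it On direct images of
pluricanonical bundles}, Algebra Number Theory {\bf 8} (2014),
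2273--2295.

\bibitem{Siu} Y.-T. Siu, {\it Effective very ampleness}, Invent. Math.
{\bf 124} (1996), 563--571.

\bibitem{Ta} S. Takagi, {\it Formulas for multiplier ideals on singular
varieties}, Amer. J. Math. {\bf 128} (2006), 1345--1362.

\bibitem{XZ} C. Xu and Z. Zhuang, {\it Uniqueness of the minimizer of
the normalized volume function}, Camb. J. Math. {\bf 9} (2021),
149--176.

\end{thebibliography}

\end{document}
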